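\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem*{bigtheo}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}

\title{Fibrations of congruence ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a compact congruence quotient of the complex $n$-ball does not fibre over a curve of genus at least two if $n\geq 9$, and does not dominate any variety of general type of dimension $m\geq1$ if $n$ is large with respect to $m$. It follows that its fundamental group satisfies a form of superrigidity for representations of bounded dimension. The proof compares the spectral gap of the Laplacian with a Schwarz lemma for pluricanonical forms.
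\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Livn\'e (\cite{Li}) constructed compact quotients of the complex $2$-ball which map holomorphically onto curves of genus at least $2$. Their fundamental groups surject onto non-abelian free groups, so that Margulis superrigidity fails badly for lattices of $PU(2,1)$. Deraux (\cite{De}) found a three-dimensional example among the Deligne--Mostow quotients. This raises the question of whether such fibrations exist in every dimension. A related question, due to Siu (\cite{Siu}), is whether a compact ball quotient of dimension $n$ can map onto one of dimension $m$ with $2\leq m<n$. The first Betti number gives no obstruction, since Kazhdan (\cite{Ka}) showed that it is non-zero for suitable congruence lattices in every dimension. For comparison, the arithmetic lattices of $SO(n,1)$ defined by quadratic forms virtually surject onto non-abelian free groups for all $n$ (\cite{Lu}).

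Several restrictions are known. Koziarz and Mok (\cite{KM}) proved that a map between compact ball quotients which lowers the dimension is never a submersion. Klingler (\cite{Kl}) proved rigidity and boundedness of low-dimensional representations for certain congruence lattices attached to division algebras of prime degree $n+1$. His method relies on the vanishing of symmetric differentials, and so does not apply to a lattice with non-zero first Betti number. We obtain here a result for all cocompact congruence lattices, with no hypothesis on the singularities of the map.

\begin{bigtheo}
For every $m\geq 1$ there is an integer $N(m)$ such that a compact congruence ball quotient of dimension $n>N(m)$ has no dominant rational map to a variety of general type of dimension $m$.
\end{bigtheo}

The bound is explicit as soon as one knows a plurigenus of the target which is at least $2$.

\begin{bigtheo}
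Let $X$ be a compact congruence ball quotient of dimension $n$, and $X\dashrightarrow Y$ a dominant rational map to a smooth projective variety of dimension $m$. If $h^0(Y,aK_Y)\geq 2$ for an integer $a\geq1$, then
$$n\leq 4a\,m(m+1).$$
In particular $n\leq 8$ if $Y$ is a curve of genus at least $2$, $n\leq 48$ if $Y$ is a surface of general type, and $n\leq 8m(m+1)$ if $Y$ is a compact ball quotient.
\end{bigtheo}

For curves we also show that the genus of $Y$ is bounded by an absolute constant, for every $n\geq 2$, and that there is no fibration over a hyperbolic orbifold curve when $n\geq 91$. In the latter range, the commutator subgroup of $\pi_1(X)$ is therefore finitely generated, however large the first Betti number may be.

The proof consists in estimating in two ways the degree of the meromorphic function on $X$ given by the ratio of two pluricanonical forms of $Y$. We normalize degrees so that they do not change in \'etale covers. The lower bound comes from the method of Hersch (\cite{He}), developed in \cite{YY} and \cite{BLY}, and used by Zograf and Abramovich (\cite{Zo}, \cite{Ab}) to bound the gonality of modular curves. Together with the spectral gap of Bergeron and Clozel (\cite{BC}), it shows that every non-constant meromorphic function on $X$ has degree at least $(2n-1)/8$.

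The upper bound is the main point. The semistability of $\Omega^m_X$ only gives $am(n+1)$, which is of no use here. We replace it by $am(m+1)$, which does not depend on $n$. To do so, we project an Okounkov body of $X$ onto an Okounkov body of the general fibre of the map. The fibres of this projection have dimension at most $m$, and the curvature of the ball forces each of them to have a definite height.

Applying these results to Shafarevich maps, and using the factorization theorems of Zuo and Jost--Zuo, we obtain the following theorem.

\begin{bigtheo}
For every $r\geq 1$ there is an integer $n(r)$ with the following property. Let $\Gamma$ be a torsion-free cocompact congruence lattice of $PU(n,1)$ with $n>n(r)$, and $G$ a connected, absolutely almost simple group of absolute rank at most $r$.
\begin{enumerate}
\item If $G$ is defined over $\CC$, every Zariski dense representation $\Gamma\to G(\CC)$ is locally rigid.
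\item If $G$ is defined over a finite extension $K$ of $\QQ_p$, every Zariski dense representation $\Gamma\to G(K)$ is bounded.
\item Every discrete subgroup of $GL_r(\RR)$ which is a quotient of $\Gamma$ is virtually nilpotent.
\end{enumerate}
\end{bigtheo}

The last assertion applies in particular to the image of any homomorphism $\Gamma\to GL_r(\ZZ)$. By Kazhdan's examples, ``virtually nilpotent'' cannot be replaced by ``finite''.

\begin{rema}
The congruence hypothesis is used only through the spectral gap. For an arbitrary cover of degree $d$ of a congruence quotient, our bounds on $n$ are multiplied by $d$. We thus do not decide whether some non-congruence cover of large degree fibres over a curve of genus at least $2$. Likewise, we answer Siu's question only for congruence quotients and for $n>8m(m+1)$.
\end{rema}

Section \ref{prelim} fixes the normalizations and gives the lower bound for the degree. The upper bound is proved in section \ref{schwarz}, and the first two theorems are deduced in section \ref{main}. Sections \ref{curves} and \ref{reps} deal respectively with curves and with linear representations.

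\section{Preliminaries} \label{prelim}

\subsection{Ball quotients}

Let $n\geq 2$. We equip the unit ball $\BB^n\subset\CC^n$ with the K\"ahler form
$$\omega=-\frac{i}{2}\partial\bar\partial\log(1-|z|^2).$$
Its holomorphic sectional curvature is $-4$, and the $L^2$-spectrum of its Laplacian is $[n^2,+\infty[$.

\begin{defi}
A compact ball quotient is a manifold $X=\Gamma\backslash\BB^n$, where $\Gamma$ is a torsion-free cocompact lattice of $PU(n,1)$. We say that $X$ is a congruence quotient, and $\Gamma$ a congruence lattice, if there is a simply connected semisimple $\QQ$-group $\mathbf G$, with $\mathbf G(\RR)$ the product of $SU(n,1)$ and a compact group, such that $\Gamma$ contains the image of a congruence subgroup of $\mathbf G(\QQ)$.
\end{defi}

Every cocompact arithmetic lattice has a finite index subgroup of this kind. We write $\lambda_1(X)$ for the first non-zero eigenvalue of the Laplacian on functions. It can only decrease when one passes to a finite cover.

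\begin{theo}[\cite{BC}] \label{gap}
If $X$ is a compact congruence ball quotient of dimension $n$, then $\lambda_1(X)\geq 2n-1$.
\end{theo}

\begin{rema}
The exact value matters only for our explicit constants. The existence of $N(m)$ and $n(r)$ follows in the same way from any lower bound tending to infinity with $n$.
\end{rema}

Let $X$ be a compact ball quotient. We denote by $H$ the ample $\QQ$-line bundle $K_X/(n+1)$, whose first Chern form is $\omega/\pi$. Line bundles are written additively.

\begin{lemm} \label{curvature}
Let $1\leq m\leq n$, and let $c>m+1$ be rational. For $k$ sufficiently large and divisible, the bundle $\mathrm{Sym}^k(\Lambda^mT_X)\otimes\mathcal O(kcH)$ is globally generated.
\end{lemm}

\begin{proof}
Let $v$ be a tangent vector, scaled so that the curvature of $H$ in the direction $v$ is $1$. As the holomorphic sectional curvature is constant, the curvature of $T_X$ in this direction is $-(\mathrm{Id}+p_v)$, where $p_v$ is the orthogonal projection on $\CC v$. On $\Lambda^mT_X$ its eigenvalues belong to $\{-m,-m-1\}$. The $\QQ$-twisted bundle $\Lambda^mT_X\langle (m+1)H\rangle$ is therefore semipositive in the sense of Griffiths, hence nef. Thus $\Lambda^mT_X\langle cH\rangle$ is ample (\cite{La}, section 6.2), which gives the result.
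\end{proof}

\subsection{Degree of a meromorphic function}

\begin{defi}
The degree of a divisor $D$ on $X$ is
$$\deg D:=n\,\frac{D\cdot H^{n-1}}{H^n}.$$
The degree of a non-constant meromorphic function is the degree of its divisor of poles.
\end{defi}

If $\pi:X'\to X$ is an \'etale cover of degree $d$, then $\deg\pi^*D=\deg D$ and $\deg\pi_*D'=d\deg D'$. All our covers are connected. The next proposition is the classical inequality of Hersch, in the form used in \cite{BLY}. We give the proof because we need it for meromorphic maps.

\begin{prop} \label{hersch}
For every non-constant meromorphic function $t$ on $X$, one has $\lambda_1(X)\leq 8\deg t$.
\end{prop}

\begin{proof}
Identify $\PP^1$ with the unit sphere of $\RR^3$. The image under $t$ of the volume of $X$ has no atoms. By Hersch's lemma, after composing $t$ with an automorphism of $\PP^1$, its centre of mass is the origin. This does not change $\deg t$. The three coordinates $u_1,u_2,u_3$ of $t$ then have mean zero, and $\sum u_j^2=1$.

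Let $\alpha$ be the area form of the sphere, of total mass $4\pi$, and let $P$ be the divisor of poles of $t$. Computing on a resolution of the indeterminacy of $t$, we get
$$\sum_j\int_X|\nabla u_j|^2\,\frac{\omega^n}{n!}=2\int_X t^*\alpha\wedge\frac{\omega^{n-1}}{(n-1)!}=8\pi\int_P\frac{\omega^{n-1}}{(n-1)!}=8\deg t\int_X\frac{\omega^n}{n!}.$$
The $u_j$ are bounded, of finite energy, and smooth outside an analytic set of codimension at least $2$. They thus belong to $W^{1,2}(X)$. It remains to sum the three inequalities $\lambda_1(X)\int u_j^2\leq\int|\nabla u_j|^2$.
\end{proof}

\begin{coro} \label{lower}
Let $X$ be a compact congruence ball quotient, and $\pi:X'\to X$ an \'etale cover of degree $d$. Every non-constant meromorphic function $t$ on $X'$ satisfies
$$2n-1\leq 8d\deg t.$$
\end{coro}

\begin{proof}
Let $P$ be the divisor of poles of $t$, and $Z_c$ the divisor of zeros of $t-c$. The $Z_c$ are non-zero, and no two of them have a common component. For general $c$, the divisors $\pi_*Z_c$ and $\pi_*P$ therefore have no common component. The norm of $t-c$ is then a non-constant meromorphic function on $X$ with divisor of poles $\pi_*P$, hence of degree $d\deg t$. We conclude by Proposition \ref{hersch} and Theorem \ref{gap}.
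\end{proof}

\subsection{Okounkov bodies}

We follow \cite{LM}; the construction goes back to Okounkov, and was also developed in \cite{KK}. Let $V$ be an irreducible projective variety of dimension $e$, and
$$V=V_0\supset V_1\supset\dots\supset V_e$$
a flag of irreducible subvarieties, with $V_i$ of codimension $i$ and smooth at the point $V_e$. A non-zero section $s$ of a line bundle has a valuation $\nu(s)\in\ZZ_{\geq0}^e$. Its first coordinate is the order of $s$ along $V_1$. One then divides $s$ by the corresponding power of a local equation of $V_1$, restricts to $V_1$, and starts again. One has $\nu(ss')=\nu(s)+\nu(s')$.

\begin{defi}
Let $A$ be an ample $\QQ$-line bundle on $V$. Its Okounkov body $\Delta(V,A)\subset\RR^e$ is the closure of the set of the $\nu(s)/k$, where $k$ is sufficiently divisible and $s\in H^0(V,kA)$ is non-zero.
\end{defi}

\begin{theo}[\cite{LM}, Theorem 2.3] \label{okounkov}
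The set $\Delta(V,A)$ is compact and convex, of volume $A^e/e!$.
\end{theo}

When $e=0$, this body is a point, of volume $1$.

\section{A Schwarz lemma for pluricanonical forms} \label{schwarz}

In this section $X$ is any compact ball quotient of dimension $n$. Our aim is the following result.

\begin{theo} \label{upper}
Let $f:X\dashrightarrow Y$ be a dominant rational map to a smooth projective variety of dimension $m$. Let $a\geq1$, let $\sigma_0,\sigma_1\in H^0(Y,aK_Y)$ be linearly independent, and set $t=f^*(\sigma_1/\sigma_0)$. Then
$$\deg t\leq a\,m(m+1).$$
\end{theo}

\begin{rema}
The bound is attained when $f$ is the identity and the two sections have no common divisor.
\end{rema}

\subsection{The fibration}

We may replace $Y$ by a smooth projective model of the algebraic closure of $\CC(Y)$ in $\CC(X)$, and the $\sigma_i$ by their pull-backs. This changes neither $m$ nor $t$. We thus assume that the general fibre of $f$ is irreducible, and that $\sigma_1/\sigma_0$ is a morphism $Y\to\PP^1$. Let
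$$Y\longrightarrow C\overset{\varphi}{\longrightarrow}\PP^1$$
be its Stein factorization, $b$ the degree of $\varphi$, and $g$ the genus of $C$.

\begin{lemm} \label{almost}
There are dense open subsets $U\subset Y$ and $X_U\subset X$ such that $f$ induces a smooth proper surjective morphism $X_U\to U$ with connected fibres.
\end{lemm}

\begin{proof}
Let $Z$ be the normalization of the graph of $f$. As $X$ is smooth, a general point of each component of the exceptional locus of $Z\to X$ lies on a rational curve which is contracted in $X$ (\cite{Deb}, Proposition 1.43). Such a curve is not contracted in $Y$, because $Z\to X\times Y$ is finite. Now $Y$ has a non-zero pluricanonical form, so it is not uniruled. The image of the exceptional locus is therefore a proper closed subset of $Y$. Over its complement, $Z$ is identified with an open subset of $X$. We conclude by generic smoothness.
\end{proof}

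Let $L$ be the saturation of $f^*K_Y$ in $\Omega_X^m$. It is reflexive of rank one, so it is a line bundle. Over $X_U$ it is the subbundle $f^*K_U$. Since $f$ is defined in codimension one, $\sigma_0$ and $\sigma_1$ pull back to regular sections of $aL$ on $X$, which we denote by the same letters. Let $P$ be the divisor of poles of $t$. As $\sigma_1=t\sigma_0$ is regular, we have
\begin{equation} \label{poles}
\mathrm{div}(\sigma_0)\geq P.
\end{equation}

Fix a general point $y\in U$, with image $y_C$ in $C$. Let $F\subset X_U$ be the fibre over $y$; it is a smooth connected projective variety of dimension $n-m$. After shrinking $U$ around $y$, we can choose functions $z_1,\dots,z_m$ on $U$ which form a system of coordinates at $y$, such that $z_1=0$ is the fibre of $U\to C$ over $y_C$, and such that the subschemes $Z_i=\{z_1=\dots=z_i=0\}$ are smooth and irreducible. Let $V_i$ be the closure in $X$ of the inverse image of $Z_i$ in $X_U$. Then $V_i$ is irreducible and $V_m=F$. With a flag of $F$, we obtain a flag
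$$X\supset V_1\supset\dots\supset V_m=F\supset\dots\supset V_n.$$

On a resolution of $X\dashrightarrow C$, the general fibres are smooth, irreducible and algebraically equivalent, and a general fibre of $t$ is the sum of $b$ of them. Pushing forward to $X$, we see that $P$ is numerically equivalent to $bV_1$. Hence
\begin{equation} \label{degt}
\deg t=b\deg V_1.
\end{equation}

Let $\Delta=\Delta(X,H)$ and $\Delta_F=\Delta(F,H_{|F})$, with valuations $\nu$ and $\nu_F$. We write $x_1$ for the first coordinate of $\RR^n$, and $\mathrm{pr}:\RR^n\to\RR^{n-m}$ for the projection on the last $n-m$ coordinates.

\begin{lemm} \label{projection}
We have $\mathrm{pr}(\Delta)\subset\Delta_F$.
\end{lemm}

\begin{proof}
Let $s$ be a non-zero section of $kH$. For $i\leq m$, the function $z_i\circ f$ is an equation of $V_i$ in the whole of $V_{i-1}\cap X_U$. The first $m$ steps in the definition of $\nu(s)$ can thus be carried out on $X_U$, and they produce a non-zero section $\bar s\in H^0(F,kH)$. By definition $\mathrm{pr}(\nu(s))=\nu_F(\bar s)$.
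\end{proof}

\subsection{Extension of sections from the fibre}

We fix a rational number $c>m+1$.

\begin{lemm} \label{extension}
For $k$ sufficiently large and divisible, the restriction map
$$H^0(X,k(cH-L))\longrightarrow H^0(F,kcH)$$
is surjective. Here $L_{|F}$ is trivialized by $dz_1\wedge\dots\wedge dz_m$.
\end{lemm}

\begin{proof}
Choose a rational number $c'$ with $m+1<c'<c$. The morphism $\Lambda^mT_X\to -L$ dual to the inclusion of $L$ is surjective over $X_U$. By Lemma \ref{curvature}, there is an integer $k_0$ such that the global sections of $k_0(c'H-L)$ have no common zero on $X_U$, and such that $k_0(c-c')H$ is very ample. Taking products, we see that the image $W$ of $H^0(X,k_0(cH-L))$ in $H^0(F,k_0cH)$ defines a closed embedding of $F$. By Serre vanishing, $\mathrm{Sym}^jW\to H^0(F,jk_0cH)$ is surjective for $j$ large.
\end{proof}

\begin{prop} \label{height}
Let $h=b/(ac)$. Every point of $\Delta_F$ is the image under $\mathrm{pr}$ of a point of $\Delta$ with $x_1\geq h$.
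\end{prop}

\begin{proof}
For $k\geq1$, the divisor $k\varphi^*(\infty)-(kb-g)y_C$ on $C$ has degree $g$. By the Riemann--Roch theorem, there is a non-zero rational function $\psi_k$ on $C$ with
$$\mathrm{div}(\psi_k)\geq(kb-g)y_C-k\varphi^*(\infty).$$
Its poles on $X$ are bounded by $kP$. By (\ref{poles}), $\tau_k=\psi_k\sigma_0^k$ is a regular section of $akL$ on $X$. It vanishes to order at least $kb-g$ along $V_1$. Over $X_U$ it is the pull-back of a section of $akK_U$, so that $\mathrm{pr}(\nu(\tau_k))=0$.

Let $l$ be sufficiently divisible, and let $s\in H^0(F,lacH)$ be non-zero. For $j$ sufficiently large and divisible, Lemma \ref{extension} gives a section $s_j$ of $jla(cH-L)$ on $X$ which restricts to $s^j$. Then $s_j\tau_{jl}$ is a section of $jlacH$, and defines the point
$$p_j=\frac{\nu(s_j\tau_{jl})}{jlac}\in\Delta,\qquad x_1(p_j)\geq\frac{jlb-g}{jlac},\qquad \mathrm{pr}(p_j)=\frac{\nu_F(s)}{lac}.$$
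A limit point of $(p_j)$ lies in $\Delta\cap\{x_1\geq h\}$, above $\nu_F(s)/(lac)$. The compact set $\mathrm{pr}(\Delta\cap\{x_1\geq h\})$ thus contains a dense subset of $\Delta_F$, and so contains $\Delta_F$.
\end{proof}

\subsection{Upper bound for the degree}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $\Delta_0=\{0\}\times\Delta(V_1,H_{|V_1})$. Since $H$ is ample, the sections of its large multiples extend from $V_1$ to $X$, so $\Delta_0\subset\Delta$.

Let $w\in\mathrm{pr}(\Delta_0)$, and let $\Delta_0^w\subset\Delta^w\subset\RR^m$ be the fibres of $\Delta_0$ and $\Delta$ over $w$. By Lemma \ref{projection}, $w$ belongs to $\Delta_F$. By Proposition \ref{height}, the convex set $\Delta^w$ contains a point with $x_1\geq h$. It therefore contains a cone of height at least $h$ with base $\Delta_0^w$, and
$$\vol_m(\Delta^w)\geq\frac hm\vol_{m-1}(\Delta_0^w).$$
Integrating over $w$ and applying Theorem \ref{okounkov} to $X$ and to $V_1$, we obtain
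$$\frac{H^n}{n!}\geq\frac hm\cdot\frac{V_1\cdot H^{n-1}}{(n-1)!},$$
that is, $\deg V_1\leq m/h$. By (\ref{degt}), $\deg t\leq bm/h=amc$. We conclude by letting $c$ tend to $m+1$.
\end{proof}

\section{The non-existence theorem} \label{main}

\subsection{The main inequality}

For the applications we need to allow a finite group action. We consider the following situation.

\begin{defi} \label{situation}
Let $X$ be a compact ball quotient. An equivariant fibration of $X$ of index $d$ consists of
\begin{itemize}
\item an \'etale cover $X'\to X$ of degree $d$, and a finite Galois \'etale cover $X_1\to X'$ with group $Q$;
\item a smooth projective variety $Y$ of dimension $m\geq1$, called the base, with an action of $Q$;
\item a dominant $Q$-equivariant rational map $f:X_1\dashrightarrow Y$.
\end{itemize}
\end{defi}

The covers need not be congruence, and the order of $Q$ is arbitrary. We do not ask that the fibres of $f$ be connected.

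\begin{theo} \label{maintheo}
Let $X$ be a compact congruence ball quotient of dimension $n$, with an equivariant fibration of index $d$. If $\dim H^0(Y,aK_Y)^Q\geq2$ for an integer $a\geq1$, then
$$n\leq 4ad\,m(m+1).$$
\end{theo}

\begin{proof}
Let $t$ be the pull-back to $X_1$ of the ratio of two independent invariant sections. Theorem \ref{upper}, applied to $X_1$, gives $\deg t\leq am(m+1)$. The function $t$ is invariant under $Q$, so it comes from a function of the same degree on $X'$. By Corollary \ref{lower}, $2n-1\leq 8ad\,m(m+1)$. The result follows since $n$ is an integer.
\end{proof}

Taking $X_1=X'=X$ gives the second theorem of the introduction. We may take $a=1$ for a curve of genus at least $2$. We may take $a=2$ for a surface of general type, since $h^0(2K)=K^2+\chi(\mathcal O)\geq2$ on the minimal model. We may also take $a=2$ for a compact ball quotient $Y$ of dimension $m$. Indeed, Kodaira vanishing and Hirzebruch proportionality give $h^0(Y,2K_Y)=|\chi(\mathcal O_Y)|\binom{2m+1}{m}$ and $\chi(\mathcal O_Y)\neq0$.

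\begin{coro}
Let $X$ be a compact congruence ball quotient of dimension $n>4k(k-1)$. If $\eta_1,\dots,\eta_k$ are linearly independent holomorphic $1$-forms on $X$, then $\eta_1\wedge\dots\wedge\eta_k\neq0$.
\end{coro}

\begin{proof}
Suppose not, and let $W\subset H^0(X,\Omega^1)$ be a non-zero subspace of minimal dimension $m+1$ whose top exterior power maps to zero. Then $1\leq m\leq k-1$. Every element of $\Lambda^mW$ is decomposable, so $\Lambda^mW$ injects into $H^0(X,\Omega^m)$ by minimality. By the generalized Castelnuovo--de Franchis theorem (\cite{Ca}), $W$ is pulled back by a dominant rational map from a smooth projective variety $Y$ of dimension $m$. Then $h^0(Y,K_Y)\geq m+1$, and Theorem \ref{maintheo} gives $n\leq4m(m+1)\leq4k(k-1)$.
\end{proof}

\subsection{Varieties of general type}

\begin{theo} \label{gentype}
There is an increasing function $N$ with the following property. If a compact congruence ball quotient of dimension $n$ has an equivariant fibration of index $d$ whose base is of general type and of dimension $m$, then $n\leq d\,N(m)$.
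\end{theo}

\begin{proof}
Let $q:Y\to Y/Q$ be the quotient, and $B$ the $\QQ$-divisor defined by $K_Y=q^*(K_{Y/Q}+B)$. By the theorem of Hacon, McKernan and Xu on global quotients (\cite{HMX}, Theorem 1.4), there is an integer $a_m$, depending only on $m$, such that $\lfloor a_m(K_{Y/Q}+B)\rfloor$ defines a birational map. The sections of this divisor pull back to invariant sections of $a_mK_Y$. Theorem \ref{maintheo} thus applies with $a=a_m$, and we take $N(m)=\sum_{j\leq m}4a_j\,j(j+1)$.
\end{proof}

The case $X_1=X'=X$ is the first theorem of the introduction.

\section{Case of curves} \label{curves}

When the base is a curve, one can compare the eigenvalues directly. Let $\Sigma=\Lambda\backslash\BB^1$ be a compact hyperbolic orbifold curve, where $\Lambda\subset PU(1,1)$ may have torsion. We denote by $\lambda_1(\Sigma)$ its first non-zero eigenvalue for the metric of curvature $-1$.

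\begin{defi}
A compact ball quotient $X=\Gamma\backslash\BB^n$ fibres over $\Sigma$ if there is a non-constant holomorphic map $\BB^n\to\BB^1$ which is equivariant for a homomorphism $\Gamma\to\Lambda$.
\end{defi}

\begin{prop} \label{compare}
If $X$ fibres over $\Sigma$, then $\lambda_1(X)\leq4\lambda_1(\Sigma)$.
\end{prop}

\begin{proof}
Let $f:X\to\Sigma$ be the induced map. Give $\Sigma$ the metric $\omega_\Sigma$ of curvature $-4$, whose first eigenvalue is $4\lambda_1(\Sigma)$. Define a function $e$ on $X$ by $nf^*\omega_\Sigma\wedge\omega^{n-1}=e\,\omega^n$. As $df$ has rank at most one, $e$ is the square of its operator norm, and $e\leq1$ by the Schwarz--Pick lemma. The general fibres of $f$ are homologous, so they have the same volume $v>0$. For a function $u$ on $\Sigma$, we have $|\nabla(u\circ f)|^2=e\,|\nabla u|^2\circ f$. Integration along the fibres gives
$$\int_X|\nabla(u\circ f)|^2=v\int_\Sigma|\nabla u|^2,\qquad\int_X(u\circ f-c)^2\geq\int_Xe\,(u\circ f-c)^2=v\int_\Sigma(u-c)^2$$
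for every constant $c$. Take for $u$ a first eigenfunction of $\Sigma$, and for $c$ the mean of $u\circ f$. As $u$ has mean zero, $\int_\Sigma(u-c)^2\geq\int_\Sigma u^2$, and the result follows.
\end{proof}

\begin{theo} \label{curvetheo}
Let $X$ be a compact congruence ball quotient of dimension $n\geq2$.
\begin{enumerate}
\item If $X$ fibres over a hyperbolic orbifold curve, then $n\leq90$.
\item If $X$ fibres over a curve of genus $g\geq2$, then $n\leq8$ and $g<2000$.
\end{enumerate}
\end{theo}

\begin{proof}
By \cite{KMP}, $\lambda_1(\Sigma)<44.89$ for every compact hyperbolic orbifold curve. Proposition \ref{compare} and Theorem \ref{gap} give $2n-1<180$, which is the first point.

For the second, the bound $n\leq 8$ has already been proved. Let $\delta$ be the diameter of the curve $\Sigma$ in curvature $-1$. The first Dirichlet eigenvalue of a hyperbolic disc of radius $R$ is at most $1/4+\pi^2/R^2$. Cheng's comparison theorem (\cite{Ch}), with $R=\delta/2$, gives
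$$\frac34\leq\frac{2n-1}{4}\leq\lambda_1(\Sigma)\leq\frac14+\frac{4\pi^2}{\delta^2}.$$
Hence $\delta\leq2\sqrt2\,\pi$. Comparing areas, $4\pi(g-1)\leq2\pi(\cosh\delta-1)$, and $\cosh(2\sqrt2\,\pi)<3700$.
\end{proof}

\begin{coro}
Let $\Gamma$ be a torsion-free cocompact congruence lattice of $PU(n,1)$, with $n\geq2$. Every free quotient of $\Gamma$ has rank less than $2000$, and rank at most $1$ if $n\geq9$. If $n\geq91$, the commutator subgroup of $\Gamma$ is finitely generated.
\end{coro}

\begin{proof}
A free quotient of rank $k\geq2$ gives a subspace of dimension $k$ of $H^1(X,\CC)$ which is isotropic for the cup product. By \cite{Ca}, $X$ then fibres over a curve of genus at least $k$. By Delzant's theorem (\cite{Dz2}), if the commutator subgroup of the fundamental group of a compact K\"ahler manifold is not finitely generated, the manifold fibres over a hyperbolic orbifold curve. We conclude by Theorem \ref{curvetheo}.
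\end{proof}

\section{Case of linear representations} \label{reps}

In this section $X=\Gamma\backslash\BB^n$ is a compact congruence ball quotient, $\Gamma'\subset\Gamma$ is a subgroup of finite index $d$, and $X'=\Gamma'\backslash\BB^n$.

\subsection{Shafarevich maps}

Let $M$ be a smooth projective variety and $\rho$ a representation of $\pi_1(M)$. Campana and Koll\'ar (\cite{Cam}, \cite{Ko}) attach to $\rho$ a dominant rational map $M\dashrightarrow \mathrm{Sh}_\rho(M)$ with connected fibres, unique up to birational equivalence. It is characterized as follows: an irreducible subvariety through a very general point is contained in a fibre if and only if the fundamental group of its normalization has finite image under $\rho$. We write $m(\rho)$ for the dimension of $\mathrm{Sh}_\rho(M)$. It is invariant under finite \'etale covers and blow-ups, and it is positive if the image of $\rho$ is infinite. We shall use two results.

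\begin{theo}[\cite{Zu2}, \cite{CCE}] \label{shaf}
Suppose that $\rho$ is Zariski dense in a connected semisimple complex group. Then there is a finite \'etale cover $M_1\to M$ such that $\mathrm{Sh}_\rho(M_1)$ is of general type.
\end{theo}

Recall that a Zariski dense representation is locally rigid if it is an isolated point of the character variety.

\begin{theo}[\cite{Zu1}, \cite{JZ}] \label{factor}
Suppose that $\rho$ is Zariski dense in an absolutely almost simple group $G$. Suppose either that the base field is $\CC$ and $\rho$ is not locally rigid, or that it is a finite extension of $\QQ_p$ and $\rho$ is unbounded. Then, after a finite \'etale cover and a blow-up, $\rho$ factors through a morphism to a variety of dimension at most the absolute rank of $G$. In particular $m(\rho)\leq\mathrm{rk}\,G$.
\end{theo}

\begin{prop} \label{shafbound}
Let $\rho$ be a Zariski dense representation of $\Gamma'$ in a non-trivial connected semisimple complex group. Then $n\leq d\,N(m(\rho))$.
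\end{prop}

\begin{proof}
Let $X_1\to X'$ be the cover given by Theorem \ref{shaf}. Passing to a further cover replaces $\mathrm{Sh}_\rho(X_1)$ by a generically finite cover, which is still of general type. We may thus assume that $X_1\to X'$ is Galois, with group $Q$. Since $\rho$ is defined on $\Gamma'$, the characterization of the Shafarevich map shows that $Q$ permutes its fibres, and so acts birationally on $\mathrm{Sh}_\rho(X_1)$. By equivariant resolution, there is a smooth projective model on which this action is regular. We obtain an equivariant fibration of index $d$, to which Theorem \ref{gentype} applies.
\end{proof}

\subsection{Rigidity}

\begin{theo} \label{rigid}
Suppose that $n>d\,N(r)$, and let $G$ be a connected, absolutely almost simple group of absolute rank at most $r$. A Zariski dense representation of $\Gamma'$ in $G$ is locally rigid if the base field is $\CC$, and bounded if the base field is a finite extension of $\QQ_p$.
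\end{theo}

\begin{proof}
Otherwise $m(\rho)\leq r$ by Theorem \ref{factor}. This contradicts Proposition \ref{shafbound}, which we apply in the second case after embedding the base field in $\CC$.
\end{proof}

\subsection{Discrete representations}

\begin{theo}
If $n$ is large enough with respect to $r$, every homomorphism $\rho:\Gamma\to GL_r(\RR)$ with discrete image has virtually nilpotent image.
\end{theo}

\begin{proof}
\underline{Step 1:} we show that the image is virtually solvable. Let $\mathbf H$ be its Zariski closure, and $\mathfrak s$ the quotient of the Lie algebra of $\mathbf H(\RR)$ by its radical. Suppose that $\mathfrak s\neq0$. The adjoint action gives $\bar\rho:\Gamma\to\Aut(\mathfrak s)$. There are finitely many real semisimple Lie algebras of dimension at most $r^2$, and their automorphism groups have finitely many components. The group $\Gamma'=\bar\rho^{-1}(\Aut(\mathfrak s)^0)$ therefore has index at most a constant $d_1(r)$. Its image is Zariski dense in the adjoint group of $\mathfrak s_\CC$.

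This image is also discrete. Indeed, by Auslander's theorem (\cite{Ra}, Theorem 8.24), the closure of the projection of a discrete subgroup modulo the radical has a solvable identity component. The Lie algebra of this component is normalized by a Zariski dense subgroup, so it is a solvable ideal of $\mathfrak s$, hence zero. The quotient of $\mathbf H(\RR)^0$ by its radical has finite centre, so discreteness persists in $\Aut(\mathfrak s)$.

Assume $n>d_1(r)N(r^4)$. By Theorem \ref{rigid}, the representation of $\Gamma'$ in each simple factor of the adjoint group of $\mathfrak s_\CC$ is locally rigid. By Simpson's theorem (\cite{Si}, Lemma 4.5), the local system $\mathfrak s_\CC$ on $X'$ underlies a polarized complex variation of Hodge structure. Its period domain $\mathcal D$ is open in a flag variety of the vector space $\mathfrak s_\CC$, so $\dim\mathcal D\leq r^4$. Let $\Lambda$ be a torsion-free subgroup of finite index in $\bar\rho(\Gamma')$, and $X_1\to X'$ the corresponding cover. Being discrete, $\Lambda$ acts freely and properly on $\mathcal D$. The components of the fibres of the period map $X_1\to\Lambda\backslash\mathcal D$ have trivial monodromy, and dimension at least $n-r^4$. Hence $m(\bar\rho)\leq r^4$, which contradicts Proposition \ref{shafbound}. Thus $\mathfrak s=0$.

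\underline{Step 2:} we show that the image is virtually nilpotent. A virtually solvable subgroup of $GL_r(\CC)$ has a triangularizable subgroup of index at most a constant $d_2(r)$ (\cite{We}, chapter 10). Let now $\Gamma'$ be the inverse image of this subgroup. The complex Zariski closure of $\rho(\Gamma')$ is a semidirect product $\mathbf U\rtimes\mathbf T$, with $\mathbf U$ unipotent and $\mathbf T$ diagonalizable. If $\mathbf T^0$ acts trivially on the abelianization of $\mathbf U$, then it acts trivially on $\mathbf U$, and $\rho(\Gamma)$ is virtually nilpotent.

Otherwise, $\mathbf U\rtimes\mathbf T$ surjects onto the group of affine transformations of the line. The resulting affine action of $\Gamma'$ has no fixed point, and its linear part $\chi$ has infinite order. In particular $H^1(\Gamma',\CC_\chi)\neq0$. By the theorem of Beauville, Simpson and Campana (see \cite{Dz1}), the existence of such a non-torsion character implies that $X'$ fibres over a hyperbolic orbifold curve $\Sigma$. Choose a finite Galois orbifold cover of $\Sigma$ by a curve of genus at least $2$. A component of its pull-back to $X'$ gives an equivariant fibration of index at most $d_2(r)$. By Theorem \ref{gentype}, this is impossible if $n>d_2(r)N(1)$.
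\end{proof}

Together with the case $d=1$ of Theorem \ref{rigid}, this proves the third theorem of the introduction.

\end{document}
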